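# Divisible convex domains with properly embedded simplices of every possible dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $2\le n<d$ we construct an irreducible, non-homogeneous divisible convex domain in $\mathbb{RP}^d$ whose largest properly embedded simplices have dimension $n$. The dividing group is hyperbolic relative to free abelian subgroups, which answers a question of Blayac and Viaggi. In every dimension $d\ge3$ we also obtain non-compact finite-volume convex projective manifolds containing a totally geodesic $(d-1)$-torus, and we realize the diagonalizable type of generalized cusp.

## 1. Introduction

A properly convex open set $\Omega\subset\mathbb{RP}^d$ is *divisible* (resp. *quasi-divisible*) if a discrete group of projective automorphisms acts on it with compact (resp. finite-volume) quotient. A relatively open simplex $S\subset\Omega$ is *properly embedded* if $\partial S\subset\partial\Omega$. Such simplices are the flats of Hilbert geometry. If $\dim S\ge2$ then $\Omega$ is not strictly convex, and if $\Omega$ is irreducible then $\dim S\le d-1$.

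### Previous results

Ballas and Marquis [BM, Theorem 1.1] proved that for every $d\ge3$ there are irreducible, non-homogeneous, quasi-divisible domains, both strictly convex and not. They also asked which of the $d+1$ types of generalized cusp [BCL] occur in manifolds whose fundamental group is not virtually abelian. The strongest results I know on these problems are the following.

* Blayac and Viaggi [BV] constructed irreducible, non-homogeneous, non-strictly convex *divisible* domains for every $d\ge3$. Their groups are hyperbolic relative to subgroups $\mathbb Z\times\Theta$, with $\Theta$ a uniform lattice in $\mathrm{SO}(d-2,1)$, so they contain no $\mathbb Z^3$. They ask whether examples hyperbolic relative to *abelian* subgroups exist for every $d>6$ [BV, Question 1.4].
* Irreducible divisible domains with codimension-one simplices were constructed in low dimensions by Benoist [Be], Ballas–Danciger–Lee [BDL] and Choi–Lee–Marquis [CLM]. The recent account [RSS, §1.1] records examples for $d\le8$.
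* Bobb [Bo1] realized every cusp type except the diagonalizable one in every dimension.

### New results

**Theorem A.** *Let $2\le n\le d-1$. There is an irreducible, non-homogeneous properly convex domain $\Omega\subset\mathbb{RP}^d$, divided by a torsion-free Zariski-dense group $\Gamma$, such that:*

1. *the largest dimension of a properly embedded simplex in $\Omega$ is exactly $n$;*
2. *$\Gamma$ is hyperbolic relative to finitely many free abelian subgroups of ranks between $2$ and $n$, and rank $n$ occurs.*

The known strictly convex examples give the value $1$ in (1). So this invariant takes every possible value in every dimension. Part (2) answers the question of Blayac and Viaggi.

**Theorem B.** *For every $d\ge3$ there is an irreducible, non-homogeneous domain $\Omega\subset\mathbb{RP}^d$ that is quasi-divisible but not divisible, and that contains a properly embedded $(d-1)$-simplex. A subgroup $\mathbb Z^{d-1}$ of the quasi-dividing group acts cocompactly on this simplex.*

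**Corollary C.** *For every $d\ge3$ there is a non-compact properly convex $d$-manifold whose ends are all generalized cusps of diagonalizable type and whose fundamental group is not virtually abelian.*

### Method and cited tools

We tile the $n$-simplex periodically by compact hyperbolic polytopes whose Lorentzian forms fit together into a $C^1$ function. We then replace the polytopes by pieces of arithmetic hyperbolic $d$-manifolds, glued by the same local rules. The glued metric may have cone singularities, but the projective structure has none.

The gluing is a form of bending [JM]. Bending along walls that meet in a cone locus appears in [Ka, BV]. Cutting congruence manifolds along controlled families of hypersurfaces comes from [Mi, CD]. The convexity argument adapts Koszul's [Ko].

We use Witt's theorem and the standard facts on arithmetic orthogonal groups: finite covolume, cocompactness in the anisotropic case, Mahler's criterion, and finiteness of class numbers [BHC, Bor]. We also use three theorems about a group $\Gamma$ dividing $\Omega$.

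**(T1)** [IZ1] Every maximal abelian subgroup of $\Gamma$ acts cocompactly on a properly embedded simplex $S$ and is virtually $\mathbb Z^{\dim S}$.

**(T2)** [IZ2, Theorems 1.7, 1.8, 1.13, 1.18] Suppose there is a $\Gamma$-invariant, locally finite family of maximal properly embedded simplices of dimension $\ge2$, and that every properly embedded simplex of dimension $\ge2$ lies in a uniform neighbourhood of one of them. Then the maximal properly embedded simplices $S$ of dimension $\ge2$ form finitely many orbits, their stabilizers are virtually $\mathbb Z^{\dim S}$, and $\Gamma$ is hyperbolic relative to these stabilizers.

**(T3)** [Bo2] If $d\ge3$ and $\Omega$ is irreducible, the properly embedded $(d-1)$-simplices project to finitely many disjoint virtual tori in $\Omega/\Gamma$. If there is at least one, each complementary component is a properly convex manifold consisting of a compact core and cusps of diagonalizable type.

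## 2. The model

Fix $2\le n<d$. We treat two cases together.

* **Compact case:** $K=\mathbb Q(\sqrt2)$, and $\theta\in\mathbb Z[\sqrt2]\cap(n,n+1)$ has Galois conjugate less than $-(n+1)$.
* **Cusped case:** $K=\mathbb Q$ and $\theta=n+\frac12$.

Let $\mathcal O$ be the ring of integers of $K$. Choose a rational $\beta>0$ with
$$(n+1)\beta(1+\beta)<\nu:=\min(\theta-n,\ n+1-\theta),$$
and put $t=1+1/\beta$. Let $\kappa>0$ be rational. Let $V=K^{d+1}$, with coordinates $x_0,\dots,x_n$ and $z\in K^{d-n}$.

The *level* of $m\in\mathbb Z^{n+1}$ is $h(m)=\sum m_a$. Let $\Xi$ be the subgraph of the grid $\mathbb Z^{n+1}$ induced on the vertices with $0\le h(m)\le n$. A *label* at $m\in\Xi$ is a vector $\varepsilon=\pm e_a$ with $m+\varepsilon\in\Xi$. Its *direction* is $a$. A set of labels *spans a cube* if their directions are distinct and the cube they span at $m$ lies in $\Xi$.

For $m\in\Xi$ put
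$$\sigma_m=\theta-h(m)+(n+1)\beta>0,\qquad X_a=t^{-m_a}x_a,\qquad \tau_m=\frac1{\sigma_m}\sum_a X_a,\qquad u_a=X_a-\beta\tau_m .$$
Then $\sum u_a=(\theta-h(m))\tau_m$. Define the quadratic form
$$\begin{aligned}q_m&=\sum X_a^2-(1+2\beta)\sigma_m\tau_m^2+\kappa|z|^2\\&=\sum u_a(u_a-\tau_m)-(n+1)\beta(1+\beta)\tau_m^2+\kappa|z|^2.\end{aligned}\tag{1}$$
Define also functionals, a lattice in $V$, and a cone in $V_{\mathbb R}$:
$$\ell_{m,-e_a}=u_a,\qquad \ell_{m,e_a}=u_a-\tau_m,$$
$$L_m=\{\tau_m,u_a,z_i\in\mathcal O\text{ for all }a,i\},\qquad P_m=\{z=0,\ \tau_m>0,\ 0\le u_a\le\tau_m\text{ for all }a\}.$$

Let $\Lambda=\{\mu\in\mathbb Z^{n+1}:h(\mu)=0\}\cong\mathbb Z^n$. The map $g_\mu=\operatorname{diag}(t^{\mu_0},\dots,t^{\mu_n},1,\dots,1)$ carries the data at $m$ to the data at $m+\mu$. So there are only $n+1$ sets of data up to isomorphism.

Gram matrices of functionals are taken with respect to the dual form. A family of $j$ functionals is *primitive* if it maps $L_m$ onto $\mathcal O^j$.

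**Lemma 1.**

(a) *The form $q_m$ has signature $(d,1)$, is negative on $P_m$, and is positive definite on $\ker\tau_m$. In the compact case its Galois conjugate is positive definite.*

(b) *Let $m'=m+\varepsilon\in\Xi$ and $\ell=\ell_{m,\varepsilon}$. Then $\ell_{m',-\varepsilon}$ is a positive multiple of $\ell$, and $q_{m'}-q_m\in K^\times\ell^2$. The functionals $\tau_{m'}-\tau_m$ and $\ell_{m',\varepsilon'}-\ell_{m,\varepsilon'}$, for $\varepsilon'\ne\pm\varepsilon$, lie in $K\ell$. Moreover $L_m\cap\ker\ell=L_{m'}\cap\ker\ell$.*

(c) *If a set $E$ of labels spans a cube, then $|E|\le n$ and $(\ell_{m,\varepsilon})_{\varepsilon\in E}$ is primitive with positive definite Gram matrix. Otherwise its Gram matrix has a negative eigenvalue.*

(d) *Take a cube in $\Xi$ with vertices $m_I=m+\sum_{a\in I}e_a$, $I\subset J$, and any signs $\omega_a=\pm1$ for $a\in J$. Put*
$$O_I=\{\omega_a\ell_{m_I,-e_a}\ge0\text{ for }a\in I,\quad \omega_a\ell_{m_I,e_a}\le0\text{ for }a\in J\setminus I\}.$$
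*There is a homeomorphism $V_{\mathbb R}\to\mathbb R^J\times\mathbb R^{d+1-|J|}$, linear on each $O_I$, that takes the $O_I$ to the coordinate orthants.*

(e) *The $P_m$ tile $\Delta=\{z=0,\ x_a>0\text{ for all }a\}$, with dual graph $\Xi$.*

*Proof.* (a) This follows from (1). In the compact case the conjugate of $\sigma_m$ is negative.

(b) We may assume $\varepsilon=e_a$. Write $\sigma=\sigma_m$, $W=\sum X_b$ and $Y_b=X_b/(1+\beta)$, all computed at $m$. For a cube as in (d), the functional $\tau_I=\tau_{m_I}$ satisfies
$$\sigma\tau_I-W+\sum_{b\in I}(Y_b-\tau_I)=0,\tag{2}$$
and
$$\ell_{m_I,-e_b}=\beta(Y_b-\tau_I)\quad(b\in I),\qquad \ell_{m_I,e_b}=(1+\beta)(Y_b-\tau_I)\quad(b\notin I).\tag{3}$$
Taking $I=\{a\}$ gives $Y_a-\tau_{m'}=\frac{\sigma}{\sigma-1}(Y_a-\tau_m)$. This proves the claims about functionals and lattices. Finally,
$$q_{m'}-q_m=-(1+2\beta)\Big(Y_a^2+\frac{(W-Y_a)^2}{\sigma-1}-\frac{W^2}{\sigma}\Big)=-\frac{(1+2\beta)\sigma}{\sigma-1}(Y_a-\tau_m)^2 .$$

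(c) Let $F$ be the common kernel. If $E$ contains opposite labels, then $F\subset\ker\tau_m$ is positive definite.

Otherwise let $E$ have $i$ positive and $j$ negative labels. On $F\cap\{\tau_m=1\}$, the remaining $r=n+1-i-j$ coordinates $u_a$ have sum $w=\theta-h(m)-i$. The set $E$ spans a cube exactly when $j\le h(m)\le n-i$, that is, when $0<w<r$.

In that case $r\ge1$. Primitivity follows by setting $\tau_m=0$ and using one remaining coordinate to balance the sum. Also $F$ meets $P_m$, so the Gram matrix is positive definite.

If $E$ does not span a cube, then either $r=0$ and $F\subset\ker\tau_m$, or $w$ has distance at least $\nu$ from $[0,r]$ and
$$\sum u_a(u_a-1)\ge w(w-r)/r\ge\nu.$$
By (1), $F$ is positive definite. Whenever $F$ is positive definite, its annihilator contains a negative vector, as required.

(d) Let $\chi_a(y)=y$ if $\omega_ay\ge0$, and $\chi_a(y)=0$ otherwise. For fixed $x$, the function
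$$\tau\mapsto\sigma\tau-W+\sum_{a\in J}\chi_a(Y_a-\tau)$$
is piecewise linear, with slopes among the positive numbers $\sigma_{m_I}$. It therefore has a unique zero $\tau(x)$. By (2) and (3), $O_I$ is the preimage of the corresponding orthant under $x\mapsto(Y_a-\tau(x))_{a\in J}$, and $\tau(x)=\tau_I(x)$ on $O_I$. Combine this map with a linear projection onto the common kernel of the functionals (3).

(e) Let $\varphi:\mathbb R\to\mathbb R_{>0}$ be the increasing homeomorphism equal to $t^k(\beta+\xi-k)$ for $\xi\in[k,k+1]$. Then $(\tau,\xi)\mapsto(\tau\varphi(\xi_a))_a$ is a homeomorphism $\mathbb R_{>0}\times\{\sum\xi_a=\theta\}\to\Delta$, since $\sum\varphi^{-1}(x_a/\tau)$ decreases strictly from $+\infty$ to $-\infty$ in $\tau$. The cube $m+[0,1]^{n+1}$ meets $\{\sum\xi_a=\theta\}$ exactly when $m\in\Xi$, and it corresponds to $P_m$. ∎

**Choice of $\kappa$.** In the compact case take $\kappa=1$.

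In the cusped case, $q_m$ takes the same value $-\gamma=-\frac14-(n+1)\beta(1+\beta)$ at every vertex of $P_m\cap\{\tau_m=1\}$. Choose a rational point $o$ in the relative interior of $P_0$ such that $-q_0(o)/\gamma$ is not a square. This is possible by weak approximation, because $q_0|_{z=0}$ has rank at least $3$ and so represents every element of $\mathbb Q_p$ for almost all $p$. Put $\kappa=-q_0(o)$.

Finally, multiply all $q_m$ by one positive integer so that their bilinear forms $B_m$ are integral on $L_m$.

## 3. Arithmetic states and their walls

Let $\mathbb A$ be the finite adeles of $K$, and let $\widehat L_m\subset V_{\mathbb A}$ be the closure of $L_m$. Regard $v\otimes w$ as the endomorphism $x\mapsto B_m(w,x)v$. For a positive integer $N$ put
$$U_m=\{u\in\mathrm O(B_m,\mathbb A):u-1\in N\,\widehat L_m\otimes\widehat L_m\}.$$
This is a compact open subgroup. Note that $u^{-1}-1$ is the transpose of the tensor $u-1$.

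Call a family $(\ell_{m,\varepsilon})_{\varepsilon\in E}$ *admissible* if $E$ spans a cube. In the compact case we also call admissible such a family together with $\tau_m$, and any pair $(\ell_{m,e_a},\ell_{m,-e_a})$. Admissible families are primitive and have nonzero Gram determinant. For the additional families this holds because $\theta\in\mathcal O$ and $q_m$ is anisotropic.

We take $N$ divisible by $4$ and by every prime at which one of these determinants, or the discriminant of some $L_m$, is not a unit. We also take $N$ large. Only finitely many lower bounds will be imposed on $N$, and each depends only on the model.

**Lemma 2.**

(a) *If $m'=m+\varepsilon$, then $\ell=\ell_{m,\varepsilon}$ has the same stabilizer in $U_m$ and in $U_{m'}$.*

(b) *Let $\phi_1,\dots,\phi_j$ be admissible, and let $\psi_i\in\phi_i\circ U_m$ have the same Gram matrix as the $\phi_i$. Then a single $u\in U_m$ satisfies $\psi_i=\phi_i\circ u$ for all $i$.*

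*Proof.* (a) Suppose $u\in U_m$ fixes $\ell$. Then $u-1$ and $u^{-1}-1$ have image in $H=\ker\ell$. As $L_m\cap H$ is a direct summand,
$$u-1\in N(\widehat L_m\cap H)\otimes(\widehat L_m\cap H).$$
By Lemma 1(b), this set of endomorphisms is the same for $m'$, and $u$ preserves $B_{m'}$.

(b) Work at one prime $\mathfrak p$, writing $L$ for the completed lattice and $B=B_m$. If $\mathfrak p\nmid N$, the local factor of $U_m$ is $\mathrm O(L)$. The claim is then Witt's theorem for unimodular lattices over a non-dyadic local ring.

Let $\mathfrak p\mid N$. By induction assume $\psi_i=\phi_i$ for $i<j$. Write $\psi_j-\phi_j=B(w,\cdot)$ with $w\in NL$, and put $\chi=(\phi_j+\psi_j)/2$. Equality of the Gram matrices gives $\chi(w)=0$ and $\phi_i(w)=0$ for $i<j$.

Choose $v\in L$ with $\phi_i(v)=\delta_{ij}$. Then $\chi(v)=1+B(w,v)/2$ is a unit. The endomorphism
$$A=(v\otimes w-w\otimes v)/\chi(v)\in NL\otimes L$$
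is skew, with $\chi\circ A=\psi_j-\phi_j$ and $\phi_i\circ A=0$ for $i<j$. Hence $u=(1+A/2)(1-A/2)^{-1}$ is orthogonal and satisfies $\phi_i\circ u=\psi_i$ for all $i$. Also $u-1=(1-A/2)^{-1}A\in NL\otimes L$. ∎

A **state** is a tuple $s=(m,B,\eta U_m,C)$, where:

* $m\in\Xi$;
* $B$ is a symmetric bilinear form on $V$, isometric over $K$ to $B_m$, with quadratic form $q_s$;
* $\eta:(V_{\mathbb A},B_m)\to(V_{\mathbb A},B)$ is an isometry;
* $C$ is a component of $\{q_s<0\}\subset V_{\mathbb R}$.

Put $L_s=V\cap\eta\widehat L_m$, and let $\mathbb H_s=C/\mathbb R_{>0}$, a copy of hyperbolic $d$-space. The *model state* $s_m$ has $B=B_m$, $\eta=1$ and $C\supset P_m$.

The group $G=\mathrm{GL}(V)\times\Lambda$ acts on states by
$$(g,\mu)s=(m+\mu,\ g_*B,\ g\eta g_\mu^{-1}U_{m+\mu},\ gC).$$
By finiteness of class numbers there are finitely many orbits. The stabilizer $\Gamma_s$ is a lattice in $\mathrm{Isom}(\mathbb H_s)$, cocompact in the compact case. It is torsion-free because it acts trivially on $L_s/4L_s$.

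A $K$-rational functional $\psi$ has *type* $\phi$ in $s$ if $\psi\circ\eta\in\phi\circ U_m$. A **wall** with label $\varepsilon$ is a functional of type $\ell_{m,\varepsilon}$. We use the same word for its kernel. In the compact case, a **centre** is a functional of type $\tau_m$.

Walls and centres are integral on $L_s$ and have prescribed norm. It follows that the walls are locally finite in $\mathbb H_s$. A family of walls and centres is *in model position* if its Gram matrix equals that of its types.

**Lemma 3.** *Given $R$, the following holds for large $N$. Any two walls or centres $\psi,\psi'$ of a state with $|B^*(\psi,\psi')|\le R$ are in model position. In the compact case, if they also have the same type, they are equal.*

*Proof.* Let $\phi,\phi'$ be their types. By the definition of $U_m$,
$$B^*(\psi,\psi')-B_m^*(\phi,\phi')\in N\mathcal O.$$
This number is bounded. In the compact case its conjugate is bounded too, by Cauchy–Schwarz. So it vanishes for large $N$. If $\phi=\phi'$, then $\psi-\psi'$ is isotropic, and hence zero in the compact case. ∎

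Consider the walls through a nonzero $x\in\overline C$. The form $B^*$ is positive semidefinite on the annihilator of $x$, so their inner products are uniformly bounded. Lemmas 3 and 1(c) give:

**(W)** *The walls through $x$ are in model position, and their labels span a cube. Two of them with the same label are equal if $x\in C$, and agree on $x^\perp$ if $x\in\partial C$.*

**Crossing walls.** Let $\ell_1,\dots,\ell_j$ be walls of $s$ in model position, with distinct labels $\varepsilon_i$ spanning a cube $Q$. By Lemma 2(b), we can choose $\eta$ in its coset so that $\ell_i\circ\eta=\ell_{m,\varepsilon_i}$ for all $i$. For each vertex $m'$ of $Q$, put
$$s(m')=(m',\ \eta_*B_{m'},\ \eta U_{m'},\ C'),\tag{4}$$
where $C'$ is the component containing $C\cap\bigcap\ker\ell_i$.

By Lemma 1(b), these forms, and the walls attached to the edges of $Q$, are obtained from $B,\ell_1,\dots,\ell_j$ by the same $K$-rational formulas as in the model. By Witt's theorem, this configuration of forms and walls is $K$-isomorphic to the model one. In particular (4) defines states.

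For $j=1$, Lemma 2(a) shows that the new state does not depend on the choice of $\eta$. We say it is obtained by *crossing* the wall. Crossing back returns $s$. For general $j$, the states (4) are obtained by successive crossings in any order.

The case $j=2$ shows that a wall $\ell_2$ meeting $\ell_1$ in $C$ continues, after crossing $\ell_1$, to a wall in $\ell_2+K\ell_1$. So two adjacent states induce the same arrangement on their common wall.

## 4. Gluing and convexity

A **cell** is a pair $(s,P)$, where $P$ is the closure in $C$ of a component of the complement of the walls of $s$. Suppose a facet of $P$ lies in the wall $\ell$, and let $s'$ be obtained by crossing $\ell$. The same set is a facet of exactly one cell of $s'$ on the other side of $\ker\ell$. Glue these two cells along it by the identity map.

Suppose $x\in P$ lies on exactly $j$ walls. By (W) and (4), the cells glued around $x$ are $2^j$ cells, one for each state of a cube. We call their union the *star* of $x$. Near $x$, they are a linear image of the sets $O_I$ of Lemma 1(d), for some signs. Therefore the glued space is a manifold, and its tautological map $D$ to $V_{\mathbb R}$ is a local homeomorphism.

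The forms $q_s$ define a negative function $q$ on this manifold. It is $C^1$, because adjacent forms differ by a multiple of $\ell^2$.

Let $\mathcal C$ be any connected component, and let $\Gamma$ be its stabilizer in $G$. The space $M=\Gamma\backslash\mathcal C/\mathbb R_{>0}$ is a component of a space obtained by cutting and regluing the finitely many manifolds $\mathbb H_s/\Gamma_s$. So its piecewise hyperbolic metric has finite volume, and $M$ is compact in the compact case.

The action of $\Gamma$ on $\mathcal C/\mathbb R_{>0}$ is proper, since the cells are locally finite and have discrete stabilizers. It is also free. An element fixing a point preserves a cube of $\Xi$, so it has $\mu=0$. It then lies in some $\Gamma_s$, which is torsion-free.

For $x$ in a cell $(s,P)$, define a Euclidean norm on $V_{\mathbb R}$ by
$$\|v\|_{s,x}^2=\frac{q_s(v)}{-q_s(x)}+\frac{2B(x,v)^2}{q_s(x)^2}.$$
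This is half the Hessian of $-\log(-q_s)$. On $x^\perp$ it gives the hyperbolic metric. Unless they move along an affine segment, points are normalized by $q=-1$.

By Witt's theorem over $\mathbb R$, a point $y$, together with the forms of its star and their walls through $y$, is linearly equivalent to one of finitely many model configurations. So these forms, their inverses and these walls are bounded in the norm $\|\cdot\|_{s,y}$, independently of $N$.

**Lemma 4.** *There is $r_0>0$ such that, whenever $x$ lies in a cell $(s,P)$ and $\|v\|_{s,x}\le r_0$, the segment $[x,x+v]$ lifts to $\mathcal C$ starting at $x$. In the compact case $r_0$ is independent of $N$, and for each $x$ these lifts lie in the star of a single point $y\in P$, within distance $1$ of $y$.*

*Proof in the compact case.* There are $\delta_*\in(0,1)$ and $c\ge1$, independent of $N$, such that:

$(*)$ If some walls of a state pass within $\delta\le\delta_*$ of a point, they have a common point within $c\delta$ of it.

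Indeed, by Lemma 3 they have distinct labels and a model Gram matrix. This matrix is within $O(\delta^2)$ of a positive semidefinite one. There are finitely many model matrices, so for small $\delta_*$ Lemma 1(c) shows that it is positive definite. Orthogonal projection onto the common kernel gives $(*)$.

Fix a large $k>2c$, and put $\delta_i=k^{i-n-1}\delta_*$ for $0\le i\le n+1$. Let $E_i$ be the set of walls of $s$ within $\delta_i$ of $x$. Since $|E_i|\le n$, we have $E_i=E_{i+1}$ for some $i$. Choose a common point $y$ of $E_i$ within $c\delta_i$ of $x$. Then $y\in P$, and the walls of $s$ through $y$ are exactly those of $E_i$.

No state of the star of $y$ has a further wall within $k\delta_i/(2c)$ of $y$. Otherwise, by $(*)$, that wall would meet all the walls through $y$ at a point within $k\delta_i/2$ of $y$. By (4), it would continue to a wall of $s$ in $E_{i+1}\setminus E_i$.

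By Lemma 1(d) and the uniformity of stars, the star contains the lift of a Euclidean ball about $y$ of radius $c'k\delta_i$, with $c'>0$ independent of $k$ and $N$. Since $\|x-y\|_{s,y}=O(\delta_i)$, a sufficiently large $k$ gives the result.

*Proof in the cusped case.* Put $\operatorname{sys}(x)=\min\{\|p\|_{s,x}:p\in L_s\setminus0\}$. We have $|q_s(p)|\le\|p\|_{s,x}^2$, and $|\ell(p)|=O(\|p\|_{s,x})$ for walls $\ell$ through $x$. By integrality there is $\delta>0$ such that, if $\|p\|_{s,x}<\delta$, then $p$ is isotropic and lies on every wall through $x$.

Crossing a wall through $p$ preserves both $B(p,\cdot)$ and the membership of $p$ in the lattice. Hence $\min(\operatorname{sys},\delta)$ is well defined on $M$, and its logarithm is $1$-Lipschitz. By Mahler's criterion, its positive superlevel sets are compact. So $M$ is complete, and the lemma holds by compactness where $\operatorname{sys}\ge\delta/3$.

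Now let $\|p\|_{s,x}<\delta/3$. Paths of length at most $1$ from $x$ meet only walls through $p$. We claim that every state $s'$ reached by crossing such walls satisfies
$$0\le q_{s'}\le c\,q_s\quad\text{on }p^\perp,\tag{5}$$
with $c$ uniform.

Attach to $s'$ its vertex of $\Xi$, the restriction of its form to $p^\perp$, and the labelled restrictions to $p^\perp$ of its walls through $p$. By (W) and (4), the data after a crossing are determined by the data before it and the label crossed. Choose in $s$ one wall $\ell_i$ through $p$ for each label that occurs, and form their cube of states. By induction, every $s'$ has the same data as a state of this cube.

The forms in the cube differ from $q_s$ by fixed quadratic expressions in the $\ell_i$. On $p^\perp$, Cauchy–Schwarz gives $\ell_i^2\le B^*(\ell_i,\ell_i)q_s$. This proves (5).

Take $v\in p^\perp$ of small norm $r$. Put $g(\lambda)=q(x+\lambda v)$ along the lift, for as long as the lift exists and has length at most $1$. Then $g$ is $C^1$, with $g(0)=-1$ and $|g'(0)|\le2r$, and $0\le g''\le2cr^2$ piecewise. So for $\lambda\le1$, the function $g$ stays near $-1$ and the lift has speed $O(r)$. By completeness the lift extends to $\lambda=1$.

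Finally, $V_{\mathbb R}=\mathbb Rx\oplus p^\perp$ with uniformly bounded projections, and $\mathcal C$ is invariant under positive scaling. This handles all small $v$. ∎

**Proposition 5.** *The map $D$ identifies $\mathcal C$ with the cone over a properly convex domain $\Omega$. The Hilbert metric is at most a constant times the piecewise hyperbolic metric. In the compact case the two metrics are bi-Lipschitz, with constant independent of $N$.*

*Proof.* Along a lifted segment $x+\lambda v$, the function $F=-\log(-q)$ is $C^1$, and $F''=2\|v\|^2>0$ piecewise. Suppose the maximal interval of lifting is $[0,b)$ with $b<\infty$. Lemma 4 gives $F''\ge2r_0^2/(b-\lambda)^2$, so $F\to\infty$ as $\lambda\to b$.

Fix $x\in\mathcal C$. The set of endpoints of lifted segments from $x$ is open. We show it is closed. Let such endpoints $y_i$ converge to $y$. By convexity, $F$ is uniformly bounded above on the segments from $x$ to $y_i$. By continuity, the same bound holds on the maximal lift of $[Dx,Dy]$. So that segment lifts entirely, and its endpoint is $\lim y_i=y$.

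Thus any two points of $\mathcal C$ are joined by a lifted segment. Hence $D$ is injective with convex image.

The function $f=\sqrt{-q}$ is $C^1$ and concave on each cell, so it is concave. Being positive, it would be constant on any complete affine line in $\mathcal C$, contradicting $F''>0$. So $\Omega$ is properly convex.

Let $v\in x^\perp$ be a unit vector. By Lemma 4, $x+\lambda v\in\mathcal C$ for $|\lambda|\le r_0$. This bounds the Hilbert norm of $v$ from above.

In the compact case, the norms along this segment are uniformly comparable. The function $g(\lambda)=q(x+\lambda v)$ has $g'(0)=0$ and bounded $g''$, so $g'=O(\lambda)$. The formula for the norm then bounds $g''$ below by a positive constant on a uniform interval about $0$. So $f$ drops by a definite amount in both directions. By concavity, the line leaves $\mathcal C$ in bounded time in both directions. This bounds the Hilbert norm from below. ∎

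Consequently $\Gamma$ embeds as a torsion-free discrete subgroup of $\operatorname{Aut}(\Omega)$, and $M=\Omega/\Gamma$ has finite Busemann volume.

## 5. The simplex, Zariski density and Theorem B

A wall of $s_m$ with label $\varepsilon$ is congruent to $\ell_{m,\varepsilon}$ modulo $N$ on $L_m$, and has the same norm. Only finitely many integral functionals of that norm have kernel meeting a given compact subset of $\mathbb H_{s_m}$. So for large $N$, the only walls of $s_m$ meeting that subset are model walls $\ell_{m,\varepsilon}$.

In particular, $P_m$ lies in a single cell of $s_m$, which we call the *model cell*. By Lemma 1(e), the model cells lie in one component, and this component contains $\Delta$. **From now on $\mathcal C$ is this component.**

The element $(g_\mu,\mu)$ takes $s_m$ to $s_{m+\mu}$ and $P_m$ to $P_{m+\mu}$. So $\Gamma$ contains a copy of $\Lambda\cong\mathbb Z^n$ acting cocompactly on the $n$-simplex $\mathbb P\Delta$. Since the action on $\Omega$ is proper, $\mathbb P\Delta$ is properly embedded.

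**Proposition 6.** *The group $\Gamma$ is Zariski dense in $\mathrm{PGL}_{d+1}(\mathbb R)$, and $\operatorname{Aut}(\Omega)$ is discrete. Hence $\Omega$ is irreducible and non-homogeneous.*

*Proof.* Let $v$ be a vertex of $P_m\cap\{\tau_m=1\}$, and let $F_v$ be the span of $v$ and the $z$-axes. It is the intersection of $n$ walls of $s_m$. By (W), no other wall meets it inside $C$.

The elements of $\Gamma_{s_m}$ acting trivially on $F_v^\perp$ therefore preserve the model cell. They form a lattice in $\mathrm O(F_v)$. When $d-n=1$, this uses that the binary form on $F_v$ is anisotropic, which holds by the choice of $K$ or $\kappa$.

So the limit set of the stabilizer of the model cell spans every $F_v$, and hence spans $V_{\mathbb R}$. A non-elementary discrete group preserving no proper totally geodesic subspace of $\mathbb H^d$ has Zariski closure containing $\mathrm{SO}_0(d,1)$ [CG]. The Lie algebra of the Zariski closure of $\Gamma$ thus contains every $\mathfrak{so}(q_m)$. These are maximal subalgebras of $\mathfrak{sl}_{d+1}$, and adjacent ones are distinct by Lemma 1(b). This proves Zariski density.

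The Lie algebra of $\operatorname{Aut}(\Omega)$ is then a proper ideal, hence zero. Reducible domains and homogeneous domains both have non-discrete automorphism groups. ∎

**Proof of Theorem B.** Take the cusped case with $n=d-1$. We first show that $M$ is not compact.

By the choice of $\kappa$, the sum of $o$ and the unit $z$-vector is isotropic. Let $p\in L_0$ be a positive multiple of it. Along the normalized ray $o+\lambda p$, $\lambda\ge0$, the norm of $p$ decreases to zero. No model wall meets this ray or contains $p$.

Suppose a wall $\ell$ of $s_0$, with label $\varepsilon$, meets the ray at $x$. Then $|\ell(p)|=O(\|p\|_{s_0,x})$ is bounded. For large $N$, the congruence gives $\ell(p)=\ell_{0,\varepsilon}(p)\ne0$. So $x$ lies in a compact part of the ray that does not depend on $N$. For large $N$ this forces $\ell$ to be a model wall, a contradiction.

The ray therefore stays in the model cell, and $\operatorname{sys}\to0$ along it. So $M$ is not compact. Since $M$ has finite volume, $\Gamma$ has finite index in the discrete group $\operatorname{Aut}(\Omega)$. Hence $\Omega$ is not divisible. ∎

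## 6. Control of all simplices: proof of Theorem A

We now work in the compact case. We show that every simplex of dimension at least two stays near centres, and that connected families of centres have abelian stabilizers.

### Paths in $\Xi$

A *move* on an edge path in $\Xi$ either deletes a backtrack, or replaces two consecutive sides of a square of $\Xi$ by the other two.

**Lemma 7.** *Moves reduce every closed path to a point. If the endpoints of a path differ by at least $2$ in some coordinate, moves produce a path with two consecutive equal steps.*

*Proof.* Consider a subpath $e_aw$, where $w$ has no step in direction $a$ and ends at level at least $1$. Each visit of $w$ to level $0$ has the level pattern $1,0,1$. It can be deleted or replaced by $1,2,1$, since $n\ge2$. Once $w$ avoids level $0$, the step $e_a$ can be moved past all of it. Symmetrically, in a subpath $we_a$ starting at level at most $n-1$, the step $e_a$ can be moved to the front.

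It follows that a subpath $e_aw(-e_a)$, with no step of $w$ in direction $a$, can be shortened. So can $(-e_a)we_a$, by the symmetry $m\mapsto ne_0-m$ of $\Xi$. We may thus arrange that no direction occurs with both signs. This proves the first claim.

For the second, after reversing the path if necessary, there remains a subpath $e_awe_a$ with no step of $w$ in direction $a$. The path $w$ starts at level at least $1$ and ends at level at most $n-1$. So it has a vertex with level in $[1,n-1]$. Move both steps $e_a$ to that vertex. ∎

### The graph of centres

Let $\mathcal G$ have as vertices the pairs $(s,\tau)$, where $\tau$ is a centre of $s$. Suppose a wall $\ell$ is in model position with $\tau$. By Lemma 2(b), choose $\eta$ carrying both to their types. Cross $\ell$ to reach a state $s'$ over $m'$, and put $\tau'=\tau_{m'}\circ\eta^{-1}$. By Lemma 1(b), $\tau'$ is $\tau$ plus a fixed $K$-multiple of $\ell$, so it is a centre of $s'$. Join $(s,\tau)$ to $(s',\tau')$ by an edge. The group $G$ acts on $\mathcal G$.

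**Lemma 8.** *Every component $Z$ of $\mathcal G$ maps injectively to $\Xi$. Its stabilizer $A_Z$ in $\Gamma$ embeds in $\Lambda\cong\mathbb Z^n$.*

*Proof.* A centre $\tau$ has negative norm, so its orthogonal complement is positive definite. Two walls in model position with $\tau$ therefore have uniformly bounded inner product. By Lemma 3, they are in model position with each other.

If their labels agree, they coincide. If their labels span a square, Lemma 2(b), applied to $\tau$ and both walls, lifts that square to $\mathcal G$. So moves lift to paths in $\mathcal G$, and Lemma 7 gives injectivity.

An element $(g,0)\in A_Z$ consequently fixes each $(s,\tau)\in Z$. It lies in $\Gamma_s$ and fixes the point of $\mathbb H_s$ dual to $\tau$, so it is trivial. ∎

A *gallery* is a sequence of states related by crossings. Given a Euclidean norm on $V_{\mathbb R}$, call a gallery *$\rho$-bounded* if its length, and the norms of its forms, their inverses and the crossed walls, are at most $\rho$.

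**Lemma 9.** *For each $\rho$ there is $\rho'$ such that the following hold for large $N$ and for every $\rho$-bounded gallery.*

(a) *If its first state has a centre of norm at most $\rho$, the gallery lifts from that centre to a path in $\mathcal G$ whose centres have norm at most $\rho'$.*

(b) *If its path in $\Xi$ is closed, its first and last states coincide.*

(c) *If the endpoints of its path differ by at least $2$ in some coordinate, its first state has a centre of norm at most $\rho'$.*

*Proof.* By Lemma 3, bounded walls and centres of a state with bounded inverse form are in model position. Each crossing changes the data by one of finitely many fixed formulas, and multiplies the determinant of the form by one of finitely many nonzero constants. So boundedly many crossings preserve boundedness, independently of $N$. This proves (a).

It also shows that each move lifts to bounded galleries, keeping their end states. Backtracks lift because bounded walls with the same label coincide, and squares lift by (4). The number of moves needed in Lemma 7 is bounded in terms of the length. This proves (b).

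In (c), the moves produce a state with bounded walls $\ell^-,\ell^+$ labelled $-e_a,e_a$. Since $\ell_{m,-e_a}-\ell_{m,e_a}=\tau_m$, Lemma 2(b) shows that $\ell^--\ell^+$ is a centre. Carry it back to the first state by (a). ∎

### Triangles stay near centres

**Lemma 10.** *There is $\rho_0$ such that the following holds for large $N$. If a point $x$ of a cell $(s,P)$ lies on a properly embedded triangle $T$, then $s$ has a centre $\tau$ with $\|\tau\|_{s,x}\le\rho_0$.*

*Proof.* First, the intersection of $T$ with a cell contains no hyperbolic disc of radius $1$. Suppose it does. Use Klein coordinates on the plane of $T$ centred at this disc, so that the disc has Euclidean radius $\tanh1$. For $y$ in the cone over the disc and $w\in\mathcal C$, concavity and homogeneity of $f=\sqrt{-q}$ give
$$0<f(w)\le df_y(w)=-B(y,w)/f(y),$$
where $B$ is the form of that cell. So $T$ lies in the polar disc, of radius $\coth1$. But a triangle inside a disc of radius $R$ has inradius at most $R/2$, and $\coth1<2\tanh1$. This is a contradiction.

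Let $T_r\subset T$ be the Hilbert disc of radius $r\ge1$ about $x$. The Hilbert metric makes $T$ a normed plane. By Proposition 5, $T_r$ has piecewise hyperbolic area at least $c_1r^2$. Here and below, the $c_i>0$ are independent of $r$ and $N$.

Cover a segment from $x$ by $O(r)$ of the balls from Lemma 4. This shows that the state of any cell meeting $T_r$ is joined to $s$ by a $\rho(r)$-bounded gallery, for the norm $\|\cdot\|_{s,x}$. It also shows that the points of $T_r$ have norm at most $\rho(r)$. The bound $\rho(r)$ is independent of $N$. Take $N$ large in terms of $r$.

By Lemma 9(b), at most one of these states $s'$ lies over each vertex of $\Xi$. The points of $T_r$ in cells of $s'$ lie in a ball of $\mathbb H_{s'}$ whose radius is bounded in terms of $r$. By Lemma 3, at most $2n+2$ walls of $s'$, one for each label, meet the $1$-neighbourhood of this ball. So at most $2^{2n+2}$ cells of $s'$ meet $T_r$.

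The part of $T_r$ in one such cell lies in a hyperbolic plane and has diameter $O(r)$. By the first paragraph, it lies within distance $1$ of at most $2n+2$ lines in that plane. Its area is therefore at most $c_2r$.

It follows that these states lie over at least $c_3r$ distinct vertices of $\Xi$. Fix $r$ with $c_3r>2^{n+1}$. Then two of these vertices differ by at least $2$ in some coordinate. Apply Lemma 9(c) to the gallery joining their states through $s$, and carry the resulting centre to $s$ by Lemma 9(a). ∎

### Proof of Theorem A

Let $S$ be a properly embedded simplex of dimension at least $2$. Every $x\in S$ lies on a properly embedded triangle, namely the section of $S$ by the plane through $x$ and two vertices. So each cell $(s,P)$ containing $x$ has a centre $\tau$ with $\|\tau\|_{s,x}\le\rho_0$. By Lemma 3, it is the only centre satisfying this bound, or any larger bound fixed in advance.

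Apply Lemma 9(a) within the star of $x$. Together with this uniqueness, it shows that the component of $\mathcal G$ containing $(s,\tau)$ is independent of the cell and locally constant in $x$. So $S$ determines a component $Z(S)$, equivariantly. In particular,
$$\operatorname{Stab}_\Gamma(S)\subset A_{Z(S)}\hookrightarrow\mathbb Z^n.\tag{6}$$

For a component $Z$, let $Y_Z$ be the set of $x\in\Omega$ that lie in a cell $(s,P)$ with some $(s,\tau)\in Z$ satisfying $\|\tau\|_{s,x}\le\rho_0$. Then $S\subset Y_{Z(S)}$. The family $(Y_Z)$ is equivariant and locally finite. Since $\Gamma$ acts cocompactly, the components $Z$ with $Y_Z\ne\emptyset$ form finitely many orbits, and $A_Z$ acts coboundedly on $Y_Z$.

Choose orbit representatives $Z$ among the components $Z(S)$. By Lemma 8, each $A_Z$ lies in a maximal abelian subgroup. By (T1), that subgroup acts cocompactly on a properly embedded simplex $S_Z$. Then $Y_Z$ lies in a bounded neighbourhood of $S_Z$.

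The $\Gamma$-translates of these finitely many simplices form a locally finite family, since their stabilizers act cocompactly on them. Every properly embedded simplex $S$ of dimension at least $2$ lies in a uniform neighbourhood of a member of this family. That member has dimension at least $\dim S$, by volume growth in normed spaces.

A non-maximal member lies in a larger properly embedded simplex, and hence near a member of larger dimension. So we may discard the non-maximal members, at the cost of enlarging the uniform constant.

Now (T2) applies. The group $\Gamma$ is hyperbolic relative to the stabilizers of the maximal simplices $S$ of dimension at least $2$, and these stabilizers are virtually $\mathbb Z^{\dim S}$. By (6), they are free abelian and $\dim S\le n$. The simplex $\mathbb P\Delta$ has dimension $n$. Proposition 6 gives the remaining assertions. ∎

## 7. Proof of Corollary C

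Apply Theorem A with $n=d-1$, and cut $\Omega/\Gamma$ as in (T3). Every piece is non-compact, and all its ends are cusps of diagonalizable type.

Suppose every piece had virtually abelian fundamental group. By (T1), abelian subgroups of $\Gamma$ have rank at most $d-1$. So the stabilizer of each $(d-1)$-simplex would have finite index in the stabilizers of the two adjacent complementary regions. Since $\Omega$ is connected, the stabilizers of all these simplices would be commensurable.

Then $\Gamma$ would normalize the identity component of the Zariski closure of $\{g_\mu:\mu\in\Lambda\}$, which is a nontrivial torus. This contradicts Proposition 6. So some piece has the required properties. ∎
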